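# Non-uniqueness of finite energy solutions for unforced two-dimensional micropolar fluids starting from rest

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite energy solutions of the two-dimensional micropolar equations without spin viscosity exist globally and all satisfy the energy equality. We prove that they are not unique. For all positive kinematic and vortex viscosities, and with no external force, a continuum of them arises from zero initial velocity and one compactly supported microrotation that lies in every $L^p$, $p<\infty$. This is sharp in the Lebesgue scale: uniqueness holds when $p=\infty$.

## 1. Introduction

Fix $\mu,\chi>0$ and put $\nu=\mu+\chi$. On $\mathbb R^2$ we consider

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u-2\chi\nabla^\perp h,\qquad \operatorname{div}u=0,\\
&\partial_th+u\cdot\nabla h=2\chi\omega-4\chi h,\qquad \omega=\operatorname{curl}u .
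\end{aligned}\tag{1}
$$

A *finite energy solution* is a distributional solution such that $u$ and $h$ are bounded and weakly continuous from $[0,\infty)$ to $L^2$, and $\nabla u\in L^2(\mathbb R_+\times\mathbb R^2)$.

### Known results

If a spin viscosity $\gamma\Delta h$, $\gamma>0$, is added, finite energy solutions are unique, as for the two-dimensional Navier–Stokes equations [13]. For (1), Dong and Zhang [7] proved that data in $H^s$, $s>2$, give a unique global solution in $C([0,\infty);H^s)$. Xue [14] lowered the regularity of the data, and Liu and Wang [11] treated bounded domains.

The energy level was reached by Brandolese, Busuioc, Iftimie and Perusato [2]. They proved that finite energy solutions exist for all $L^2$ data, are strongly continuous in $L^2$, and satisfy

$$
\|(u,h)(t)\|_2^2+2\int_0^t\big(\mu\|\nabla u\|_2^2+\chi\|\omega-2h\|_2^2\big)=\|(u_0,h_0)\|_2^2 .
$$

They do not consider uniqueness. To my knowledge that question was open, with no counterexample known even in the presence of a force.

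### New results

**Theorem 1.** Let $\mu,\chi>0$. There is a compactly supported $h_0\in\bigcap_{1\le p<\infty}L^p$, smooth outside the origin and with arbitrarily small $L^2$ norm, with the following property. For every $T>0$, system (1) has a continuum of finite energy solutions with data $(0,h_0)$ whose velocities are pairwise distinct on $[0,T]$. Each is a weak limit of smooth solutions and satisfies $h,\omega\in L^\infty(\mathbb R_+;L^p)$ for all $1\le p<\infty$.

A Yudovich-type argument shows that the integrability is sharp.

**Theorem 2.** If $u_0\in H^1$ is divergence free and $h_0\in L^2\cap L^\infty$, the finite energy solution is unique.

### Method and credit

The key idea of [2] is an enstrophy-like identity for the combination $h-\frac{\nu}{2\chi}\omega$, a variable that goes back to [7]. We extend that identity to all convex entropies. This shows that the vorticity splits into a diffusing part and a non-diffusing part, whose joint evolution is contractive in every $L^p$, whatever the velocity. At small scales and short times the non-diffusing part obeys the Euler equation. We then arrange a chain of unstable vortices, each of which triggers the next larger one.

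Cascades of this type recently gave non-uniqueness for the unforced Euler equation, in the work of Choi [4] and of Hou, Qin, Song and Zhang [8, 9]; see also Coiculescu [5], and [10] for the three-dimensional Navier–Stokes equations. The second angular mode of a neutral two-layer vortex, which we use, also drives [9]. Smoothing a two-layer vortex follows [3].

Those results do not apply to (1), where vorticity spreads instantly and an array of vortices is neither shielded nor stationary. They also compare a triggered evolution with a quiet reference solution. We construct no quiet solution. Instead, a degree argument shows that the cascade reaches each vortex with every possible phase.

**Notation.** We identify $\mathbb R^2$ with $\mathbb C$. We write $B_R=B(0,R)$ and $Kf=\mathsf k*f$, where $\mathsf k(x)=x^\perp/(2\pi|x|^2)$. The norm without a subscript is $\|f\|=\|f\|_1+\|f\|_4$. For every $\varrho>0$,

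$$
\|Kf\|_\infty\le C\big(\varrho^{-1}\|f\|_1+\varrho^{1/2}\|f\|_4\big).\tag{2}
$$

## 2. The exchange system

Set $q=2\chi h/\nu$, $g=\omega-q$, $a=4\chi^2/\nu$ and $b=4\chi\mu/\nu$. Then (1) becomes

$$
(\partial_t+u\cdot\nabla)q=ag-bq,\qquad (\partial_t+u\cdot\nabla)g=\nu\Delta g-ag+bq,\tag{3}
$$

with $\operatorname{curl}u=q+g$. For given $u$, this system is linear.

**Lemma 3.** Let $u$ be divergence free and smooth, with $u$ and its derivatives bounded on finite time intervals. There is $C=C(\mu,\chi)$ such that the following hold.

(a) If a source $F=(F_1,F_2)$ is added to (3), then for $1\le p\le\infty$,
$$\|(q,g)(t)\|_p\le C\|(q,g)(0)\|_p+C\int_0^t\|F\|_p .$$

(b) Suppose $|u|\le1$, $F=0$, and the data are supported in $B(x_0,\varrho/4)$. Then for $t\le T\le1$,
$$\int_{|x-x_0|>\varrho}(|q|+|g|)(t)\le Ce^{-\varrho/(4\sqrt T)}\|(q,g)(0)\|_1 .$$

*Proof.* For $F=0$ and convex $\Psi$ with $\Psi(0)=\Psi'(0)=0$,

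$$
\begin{aligned}
\frac d{dt}\int\Big[a\Psi\big(\tfrac qa\big)+b\Psi\big(\tfrac gb\big)\Big]
={}&-ab\int\Big(\Psi'\big(\tfrac qa\big)-\Psi'\big(\tfrac gb\big)\Big)\Big(\frac qa-\frac gb\Big)\\
&-\frac\nu b\int\Psi''\big(\tfrac gb\big)|\nabla g|^2\le0 .
\end{aligned}\tag{4}
$$

The case $\Psi(z)=z^2$ is the identity of [2, Lemma 3.1]. Taking $\Psi(z)=|z|^p$, by approximation, and using Duhamel's formula gives (a).

The local form of (4) for $\Psi(z)=|z|$ is $(\partial_t+u\cdot\nabla)(|q|+|g|)\le\nu\Delta|g|$. Hence, for a unit vector $\mathbf n$, the integral $\int(|q|+|g|)e^{\mathbf n\cdot(x-x_0)/\sqrt T}$ grows by at most the factor $e^{\nu+1}$ on $[0,T]$. The four coordinate directions give (b). ∎

## 3. One Euler vortex

If $\Omega\in C_c^\infty(B_2)$ is radial with mean zero, then $U=K\Omega=V(|y|)y^\perp$ is supported in $B_2$. The linearized Euler operator is
$$Lf=-U\cdot\nabla f-Kf\cdot\nabla\Omega .$$
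It generates a group on $L^2(B_2)$. In this section $y=re^{i\theta}$.

### 3.1 Linear growth

**Lemma 4.** There are such an $\Omega$, a number $\lambda$ with $\sigma=\operatorname{Re}\lambda>0$, and $\eta=\eta_2(r)e^{2i\theta}\in C_c^\infty(B_2)$ with $L\eta=\lambda\eta$ and $\int\eta\,\bar y^2\ne0$, such that the following hold for $s\ge0$.

(a) For every bounded vector field $z$, $\|e^{sL}(z\cdot\nabla\Omega)\|\le Ce^{\sigma s}\|z\|_{L^\infty(B_2)}$.

(b) For $Z=2ir\Omega'(r)e^{2i\theta}$,
$$\|e^{sL}Z-e^{\lambda s}\eta\|\le Ce^{\sigma s/2},\qquad\|\nabla e^{sL}Z\|\le Ce^{\sigma s}.$$

*Proof.* Take $0\le j\in C_c^\infty(-1,1)$ with $\int j=1$, and set $j_\iota=\iota^{-1}j(\cdot/\iota)$ for small $\iota>0$. Define $\Omega$ by
$$\Omega'=-j_\iota(r-1)+c_\iota\,j_\iota(r-\sqrt3),$$
where $c_\iota$ is chosen so that $\int r^2\Omega'dr=0$. This is the zero mean condition. As $\iota\to0$ we have $c_\iota\to1/3$. Also $V\to1/3$ uniformly on the inner layer and $V\to0$ uniformly on the outer one.

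Let $f=r^{-1}\Omega'(r)\xi(r)e^{il\theta}$ with $l\ge1$. By the Green function of the Laplacian in mode $l$, the equation $\partial_sf=Lf$ reads $\partial_s\xi=-\frac i2\mathcal T_l\xi$, where

$$
\mathcal T_l\xi(r)=2lV(r)\xi(r)+\int\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^l\xi(r')\Omega'(r')\,dr' .
$$

We work in $\mathcal H=L^2(|\Omega'|dr)$. Negative modes follow by conjugation, and mode zero is stationary.

*Modes $l\ge3$.* The two diagonal blocks of $\mathcal T_l$, one for each layer, are self-adjoint. Applying Cauchy–Schwarz to the off-diagonal blocks gives
$$\frac d{ds}\|\xi\|_{\mathcal H}^2\le\sqrt{c_\iota}\Big(\frac{1+\iota}{\sqrt3-\iota}\Big)^l\|\xi\|_{\mathcal H}^2 .$$
So $\|\xi\|_{\mathcal H}$ grows at rate at most $1/18+o(1)$, uniformly in $l\ge3$.

*Modes $l=1,2$.* Rescale both layers to $(-1,1)$. Then $\mathcal T_l$ converges in operator norm on $L^2(j)^2$ as $\iota\to0$. The limit acts on pairs of mean-zero functions as $\operatorname{diag}(2l/3,0)$, and on pairs of constants as

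$$
M_l=\begin{pmatrix}2l/3-1&3^{-1-l/2}\\-3^{-l/2}&1/3\end{pmatrix}.
$$

The matrix $M_1$ is nilpotent, and $M_2$ has eigenvalues $1/3\pm i/\sqrt{27}$. So for small $\iota$, the operator $-\frac i2\mathcal T_2$ has a simple eigenvalue $\lambda$ with real part $\sigma$ close to $1/(2\sqrt{27})>1/18$. All other spectrum in these two modes has real part less than $\sigma/2$. The spectral projection for $\lambda$ converges as $\iota\to0$.

Let $\eta$ be the projection of $Z$. In the limit, $Z$ corresponds to the vector $2i(1,3)$, and $f\mapsto\int f\bar y^2$ becomes $2\pi(\xi_2-\xi_1)$. The matrix $M_2$ is real with non-real eigenvalues. Hence a nonzero real vector has nonzero components along both eigenvectors, and a nonzero real functional vanishes on neither. So $\int\eta\bar y^2\neq0$ for small $\iota$, which we now fix. Since $\lambda+2iV\ne0$, the eigenvalue equation and elliptic regularity show that $\eta$ is smooth.

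By orthogonality of the modes, we obtain (a) and the first bound in (b) in $L^2$. Duhamel's formula along the flow of $U$, with $\|Kf\|_{L^4(B_2)}\le C\|f\|_2$, upgrades them to $L^4$. Finally, differentiating the mode 2 equation in $r$ gives $\frac d{ds}\|\partial_rf\|_4\le C\|f\|_4$. This proves the gradient bound. ∎

The growth rate persists under a perturbation of the drift, with no loss of derivatives. As in [1], we estimate the velocity first and then the vorticity.

**Lemma 5.** There are $\delta_0,C>0$ with the following property. Let $w$ be divergence free and Lipschitz in space, and put $\delta(s)=\int_{s_0}^s\|w\|_{L^\infty(B_3)}$. Assume
$$\delta(s_1)^{1/2}+\int_{s_0}^{s_1}\delta^{1/2}\le\delta_0 .$$
If $f\in C([s_0,s_1];L^1\cap L^4)$ solves $\partial_sf+(U+w)\cdot\nabla f+Kf\cdot\nabla\Omega=R$, then
$$e^{-\sigma s_1}\|f(s_1)\|\le C\mathcal M,\qquad \mathcal M:=e^{-\sigma s_0}\|f(s_0)\|+\int_{s_0}^{s_1}e^{-\sigma s}\|R\|\,ds .$$

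*Proof.* Let $X_w(s,s')$ be the flow of $U+w$, and let $S_w(s,s')$ be its transport propagator, which preserves $\|\cdot\|$. The field $z=Kf|_{B_2}$ satisfies
$$z(s)=z_0(s)+\int_{s_0}^s\mathcal K_w(s,s')z(s')\,ds',\qquad \mathcal K_w(s,s')z=-KS_w(s,s')(z\cdot\nabla\Omega),$$
where $\|z_0(s)\|_\infty\le C\big(\|f(s_0)\|+\int_{s_0}^s\|R\|\big)$. Both the supremum and the integral of $e^{-\sigma s}\|z_0(s)\|_\infty$ are at most $C\mathcal M$.

Trajectories starting in $B_2$ stay in $B_3$. The flow $X_0(s,s')$ has Lipschitz constant at most $C(1+s-s')$. Differentiating $X_0(s,\tau)\circ X_w(\tau,s')$ in $\tau$ therefore gives
$$|X_w(s,s')-X_0(s,s')|\le C(1+s-s')\delta(s)\quad\text{on }B_2 .$$
Both flows preserve area, and $|\mathsf k(x)-\mathsf k(x')|\le|x-x'|^{1/2}(|x|^{-3/2}+|x'|^{-3/2})$. So $\mathcal K_w-\mathcal K_0$ has norm at most $C(1+s-s')\delta(s)^{1/2}$ on $L^\infty(B_2)$.

Put $z_1=z_0+\int(\mathcal K_w-\mathcal K_0)z$. Solving $z=z_1+\int\mathcal K_0z$ gives
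$$z(s)=z_1(s)-\int_{s_0}^sKe^{(s-s')L}\big(z_1(s')\cdot\nabla\Omega\big)\,ds' .$$
By Lemma 4(a), the number $N=\sup e^{-\sigma s}\|z(s)\|_\infty$ satisfies $N\le C\mathcal M+C\delta_0N$. So $N\le C\mathcal M$ if $\delta_0$ is small. We conclude from $\|f(s_1)\|\le\|f(s_0)\|+\int(\|R\|+C\|z\|_\infty)$. ∎

### 3.2 The unstable orbit

**Lemma 6.** There is an Euler vorticity $\Omega+f_*(s)$, $s\in\mathbb R$, such that
$$\|f_*(s)\|\le C_*\min(1,e^{\sigma s}),\qquad \|f_*(s)-\operatorname{Re}(e^{\lambda s}\eta)\|\le Ce^{2\sigma s}.$$
For each $M$, the functions $f_*(s)$, $s\le M$, are supported in a common ball and satisfy $\|\nabla f_*(s)\|\le C_Me^{\sigma s}$.

*Proof.* Let $\Omega+f$ be the smooth Euler solution with $f(-N)=\operatorname{Re}(e^{-\lambda N}\eta)$, and put $w=Kf$. Lemma 5 and a continuity argument give $\|f\|\le Ce^{\sigma s}$ and $\operatorname{supp}f\subset B_3$ on $[-N,-s_*]$. Here $C$ and $s_*$ are independent of $N$. The difference $f-\operatorname{Re}(e^{\lambda s}\eta)$ solves the equation of Lemma 5 with source $-w\cdot\nabla\operatorname{Re}(e^{\lambda s}\eta)$, so its norm is at most $Ce^{2\sigma s}$.

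Let $a_1=\|\partial_\theta f\|_4$ and $a_2=\|\nabla f\|_4$. We have $\|w\|_{W^{1,\infty}}\le Ca_2$ and $\|\nabla(w\cdot\nabla\Omega)\|_4\le Ce^{\sigma s}$. The field $\partial_\theta$ commutes with $U\cdot\nabla$. The commutator $[\nabla,U\cdot\nabla]f$ equals $\nabla V\,\partial_\theta f$ plus a vector orthogonal to $\nabla f$. Hence
$$a_1'\le C(a_2^2+e^{\sigma s}),\qquad a_2'\le C(a_1+a_2^2+e^{\sigma s}).$$
As long as $a_2^2\le e^{\sigma s}$, integration gives $a_1+a_2\le Ce^{\sigma s}$. After enlarging $s_*$, this holds on all of $[-N,-s_*]$.

Let $N\to\infty$ along a subsequence, using Arzelà–Ascoli. Continue the limit beyond $-s_*$ by the classical global theory for compactly supported Hölder vorticity. Its velocity is Lipschitz, so it propagates $W^{1,4}$ regularity, and the $L^p$ norms of the vorticity are conserved. ∎

For $|\zeta|=1$, put $f_*^\zeta(y,s)=f_*(\zeta^{1/2}y,s)$, with either square root. It satisfies Lemma 6 with $\zeta\eta$ in place of $\eta$.

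### 3.3 The emitted quadrupole

For $\omega\in L^1$ and a complex-valued $\varphi$ with bounded Hessian, set
$$\mathcal B_\varphi(\omega)=\frac12\iint\mathsf k(y-y')\cdot\big(\nabla\varphi(y)-\nabla\varphi(y')\big)\,\omega(y)\omega(y')\,dy\,dy' .$$
This is the symmetrized form of $\int\omega\,K\omega\cdot\nabla\varphi$. It vanishes if $\omega$ is radial about some point. Let $\operatorname{dist}\omega$ be the $L^1$ distance from $\omega$ to the set of such functions. The kernel is bounded by $C\|\nabla^2\varphi\|_\infty$, so

$$
|\mathcal B_\varphi(\omega)|\le C\|\nabla^2\varphi\|_\infty\|\omega\|_1\operatorname{dist}\omega .\tag{5}
$$

We write
$$\mathcal B(\omega)=\mathcal B_{y^2}(\omega)=\frac i{2\pi}\iint\frac{y-y'}{\overline{y-y'}}\,\omega(y)\omega(y')\,dy\,dy' .$$
This functional is translation invariant. Put $\beta(s)=\mathcal B(\Omega+f_*(s))$. Then $\mathcal B(\Omega+f_*^\zeta)=\bar\zeta\beta$ and $|\beta(s)|\le C\min(1,e^{\sigma s})$.

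By the Euler equation, $\beta=\frac d{ds}\int f_*y^2$. As $s\to-\infty$,
$$\int f_*y^2=\tfrac12\,\overline{e^{\lambda s}\textstyle\int\eta\bar y^2}+O(e^{2\sigma s}),$$
so $\beta\not\equiv0$. The transform $\int e^{-zs}\beta(s)\,ds$ is therefore holomorphic and not identically zero on $0<\operatorname{Re}z<\sigma$. Its zeros are isolated, so we can fix $\rho$ with

$$
\rho\ge\max(10^6,16C_\sharp/\sigma),\qquad I_*:=\int_{\mathbb R}e^{-\lambda s/\rho}\beta(s)\,ds\ne0 .\tag{6}
$$

Here $C_\sharp$ is the constant in (17) below, which depends only on $\mu,\chi,\Omega$.

## 4. The array

Set

$$
A_j=\rho^j,\quad r_j=e^{-10^j},\quad x_j=2^{-j},\quad D_j=B(x_j,4^{-j}),\quad T_j=\frac{50\cdot10^j}{\sigma A_j},\tag{7}
$$

and let $2D_j=B(x_j,2\cdot4^{-j})$. Note that $r_{j+1}=r_j^{10}$ and $T_j\to0$. For a large integer $k_0$, define
$$\Omega_j(x)=A_j\Omega\Big(\frac{x-x_j}{r_j}\Big),\qquad h_0=\frac\nu{2\chi}\sum_{j\ge k_0}\Omega_j .$$
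For every $p<\infty$, the series $\sum A_jr_j^{2/p}$ converges. So $h_0$ has the regularity stated in Theorem 1, and $\|h_0\|_2\to0$ as $k_0\to\infty$.

**Approximate solutions.** Let $n>k_0$ and $\zeta\in\mathbb S^1$. For $k_0\le j\le n$ prescribe $g_j(0)=-\Omega_j$. Prescribe $q_j(0)=\Omega_j$ for $j<n$, and
$$q_n(0)=\Omega_n+r_n^{40}A_n\operatorname{Re}(\zeta\eta)\Big(\frac{\cdot-x_n}{r_n}\Big).$$
The total initial vorticity is the last term alone. It has mean zero, so its velocity lies in every $H^s$, and this velocity tends to $0$ in $L^2$ as $n\to\infty$.

Let $(u,h)$ be the global smooth solution [7] with $(q,g)(0)=\sum_j(q_j,g_j)(0)$. Let $(q_j,g_j)$ solve the linear system (3) with this $u$, and put $\omega_j=q_j+g_j$ and $u_j=K\omega_j$. Then $\omega=\sum\omega_j$ and $u=\sum u_j$. All indices range over $[k_0,n]$, and absent terms are zero.

Each $\omega_j$ depends continuously on $\zeta$ in $C([0,T];L^1)$, for every $T$. Indeed, the energy estimate for a difference of smooth solutions gives continuity of $u$ in $C([0,T];L^2)$. Then Lemma 3(a) applies with $p=1$ and source $(u^{\zeta}-u^{\zeta'})\cdot\nabla(q_j,g_j)^{\zeta}$.

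**Radial backgrounds.** Let $(q_j^\circ,g_j^\circ)$ solve (3) with zero drift and data $(\Omega_j,-\Omega_j)$. Let $u_j^\circ=K(q_j^\circ+g_j^\circ)$. The pair is radial about $x_j$, so $u_j^\circ\cdot\nabla(q_j^\circ,g_j^\circ)=0$. By Lemma 3(a) and (2),

$$
\|(q_j,g_j)\|_p+r_j\|\nabla(q_j^\circ,g_j^\circ)\|_p\le CA_jr_j^{2/p},\qquad \|u_j\|_\infty+\|u_j^\circ\|_\infty\le CA_jr_j .\tag{8}
$$

We take $k_0$ so large that $\sum_jCA_jr_j\le1$.

Write $O(r_k^\infty)$ for a quantity that is $O(r_k^N)$ for every $N$. By (6), $4^{-k}T_k^{-1/2}\ge c\cdot 79^k$. Lemma 3(b) and interpolation with (8) give, for $j\le k+1$ and $t\le T_k$,

$$
\|1_{D_j^c}(q_j,g_j,q_j^\circ,g_j^\circ,\nabla q_j^\circ,\nabla g_j^\circ)\|+\sup_{D_j^c}|u_j^\circ|=O(r_k^\infty).\tag{9}
$$

For the last term we used that $q_j^\circ+g_j^\circ$ is radial with mean zero. The discs $2D_j$, $j\le k+1$, are at mutual distance at least $2^{-k}/4$. Also $\sum_{j\ge k+2}\|u_j\|_\infty\le r_k^{99}$.

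**The induction statement.** Given a time $t_k$, set
$$\Theta_k(y,s)=A_k^{-1}\omega_k(x_k+r_ky,\;t_k+s/A_k),\qquad I_k=\int_{\mathbb R}e^{-\lambda s/\rho}\mathcal B(\Theta_k(s))\,ds,$$
with $\Theta_k=0$ for $s<-A_kt_k$. By (8), we can fix $C_0\ge C_*+1$ such that $\|\Theta_k\|_1\le C_0$ always holds.

**Proposition 7.** If $k_0$ is large enough, then for all $n>k_0$ and $k_0\le k\le n$ there are continuous functions $t_k(\zeta)\in[0,0.9\,T_k]$ and $\zeta_k(\zeta)\in\mathbb S^1$ such that:

(i) $\operatorname{dist}\Theta_k(s)\le C_0\min(1,e^{\sigma s/2})$ for all $s$;

(ii) $|I_k-\bar\zeta_kI_*|\le|I_*|/4$;

(iii) the map $\zeta\mapsto\zeta_k$ has degree $\pm1$.

## 5. Proof of Proposition 7

We use downward induction on $k$. Thus either $k=n$, or the statement holds for $k+1$. Write
$$r=r_k,\qquad A=A_k,\qquad d=2^{-k},\qquad s=At\in[0,AT_k].$$
This time interval has length $O(10^k)$. Constants are independent of $k,k_0,n,\zeta$. The symbol $o(1)$ refers to $k\to\infty$, uniformly in $k_0,n,\zeta$. It suffices to carry out the step for all large $k$.

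### Step 1. The predicted response

Suppose first that $k<n$. Put
$$\varepsilon=r^{40}d^{-4},\qquad\tau=s-At_{k+1},\qquad W(s)=\varepsilon e^{\sigma\tau-\sigma|\tau|/2},$$
and
$$c(s)=-\frac{12\rho\varepsilon}\pi\int_{-\infty}^{\rho\tau}\mathcal B(\Theta_{k+1}(s'))\,ds' .$$
Step 3 will identify $c$ as the strain exerted by vortex $k+1$ on vortex $k$. By (i) for $k+1$ and (5),

$$
\varepsilon\int_{-\infty}^{\rho\tau}\operatorname{dist}\Theta_{k+1}\le CW,\qquad|c|\le CW .\tag{10}
$$

Define
$$f_1(s)=\operatorname{Re}\int_0^sc(s')e^{(s-s')L}Z\,ds',\qquad \alpha=\int_0^\infty e^{-\lambda s}c(s)\,ds=-\frac{12\rho\varepsilon}{\pi\lambda}e^{-\lambda At_{k+1}}I_{k+1}.$$
The last equality is an integration by parts.

If $k=n$, put instead $c=W=0$, $\alpha=r^{40}\zeta$ and $f_1=\operatorname{Re}(\alpha e^{\lambda s}\eta)$.

In both cases $\alpha\ne0$. We define
$$s_k=At_k=\sigma^{-1}\log(1/|\alpha|),\qquad\zeta_k=\alpha e^{\lambda s_k},\qquad E(s)=e^{\sigma(s-s_k)} .$$
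These depend continuously on $\zeta$. For $k=n$, the degree of $\zeta_k$ is $1$. For $k<n$, it equals the winding number of $I_{k+1}$, which is $-\deg\zeta_{k+1}$ by (ii). This proves (iii).

For $k<n$, property (ii) also shows that $E$ is comparable to $\varepsilon e^{\sigma\tau}$. Moreover $\sigma At_{k+1}\le10^k$. So in both cases $39\cdot10^k\le\sigma s_k\le42\cdot10^k$, and $t_k\le0.9\,T_k$. For fixed $M$,

$$
E\ge r^{42},\qquad W\le CE,\qquad\int_0^\infty\frac WE\le C,\qquad\int_0^{s_k+M}W=o(1).\tag{11}
$$

By Lemma 4(b), there is a constant $C_1$ such that

$$
\begin{aligned}
&\|f_1\|+\|\nabla f_1\|\le C_1E,\\
&\|f_1(s)-\operatorname{Re}(\zeta_ke^{\lambda(s-s_k)}\eta)\|=o(1)\quad\text{for bounded }s-s_k .
\end{aligned}\tag{12}
$$

Indeed, the second norm vanishes if $k=n$, and it is at most $C\varepsilon(1+\tau)e^{\sigma\tau/2}$ if $k<n$ and $\tau\ge0$.

### Step 2. The moving frame

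Let $X'(t)=(u-u_k)(X(t),t)$ with $X(0)=x_k$. Then $|X-x_k|\le T_k\le4^{-k}$. Define
$$(Q,G)(y,s)=\frac{(q_k,g_k)(X+ry,t)}A,\qquad(Q^\circ,G^\circ)(y,s)=\frac{(q_k^\circ,g_k^\circ)(x_k+ry,t)}A,$$
$$v(y,s)=\frac{(u-u_k)(X+ry,t)-(u-u_k)(X,t)}{Ar}.$$
Put $f=Q-Q^\circ$, $\tilde f=G-G^\circ$, $m=\|f\|+\|\tilde f\|$ and $\nu_k=\nu/(Ar^2)$.

We first estimate the background, in the norm $[F]=\|F\|+\|(1+|y|)\nabla F\|$. Since $\Omega=\operatorname{curl}U$ with $U\in C_c^\infty$, heat kernel bounds give $[e^{\vartheta\Delta}\Omega]\le C(1+\vartheta)^{-1/2}$ for $\vartheta\ge0$.

Iterate Duhamel's formula in the exchange terms of (3). This expresses $Q^\circ-\Omega$ and $G^\circ+e^{\nu_ks\Delta}\Omega$ as superpositions of the functions $e^{\vartheta\Delta}\Omega$, with total variation at most $e^{Ct}-1\le CT_k$. Therefore

$$
[Q^\circ-\Omega]+[G^\circ]\le C\kappa,\qquad\kappa(s):=T_k+(1+\nu_ks)^{-1/2},\qquad\int_0^{AT_k}\kappa\le C10^{-4k}.\tag{13}
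$$

The last bound uses $AT_k^2\le C(100/\rho)^k$. Note also that $1/A\le\kappa$.

Let $\tilde v=K(f+\tilde f)+v$ and $w=K(Q^\circ+G^\circ-\Omega)+\tilde v$. Subtracting the background equations gives

$$
\begin{aligned}
\partial_sf+(U+w)\cdot\nabla f&=(a\tilde f-bf)/A-\tilde v\cdot\nabla Q^\circ,\\
\partial_s\tilde f+(U+w)\cdot\nabla\tilde f&=\nu_k\Delta\tilde f-(a\tilde f-bf)/A-\tilde v\cdot\nabla G^\circ,
\end{aligned}\tag{14}
$$

with $f(0)=f_1(0)$ and $\tilde f(0)=0$.

Fix $M\ge0$ and set $\Lambda=1+C_1+C_*$. Let $\hat s\le s_k+M$ be maximal such that

$$
m\le\Lambda E\quad\text{on }[0,\hat s].\tag{15}
$$

Steps 3 and 4 take place on $[0,\hat s]$.

### Step 3. The field of the other vortices

We claim that for $|y|\le4^{-k}/r$,

$$
v=\nabla^\perp\operatorname{Re}\big(c(s)y^2\big)+v_1,\qquad|v_1|\le C(1+|y|)(dW+rE).\tag{16}
$$

For $j<k$ put
$$\delta_j=(q_j-q_j^\circ,\;g_j-g_j^\circ),\qquad N_j=r_j^{-1}\|\delta_j\|_1+r_j^{1/2}\|\delta_j\|_4 .$$
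With $\mathcal D=\bigcup_{j\le k}2D_j$, define
$$H(s)=\sum_{j<k}N_j+Ar\,m+\sup_{\mathcal D}|u_{k+1}|+r^{98}.$$
By (2) and (9), $|u_j-u_j^\circ|\le CN_j$ everywhere, and $|u_k|\le CAr\,m+O(r^\infty)$ outside $2D_k$. Hence
$$|u-u_j^\circ|\le CH\ \text{ on }D_j\quad(j<k),\qquad |u-u_{k+1}|\le CH\ \text{ on }D_{k+1}.$$

*The larger vortices.* The pair $\delta_j$ solves (3) with zero data and source $-(u-u_j^\circ)\cdot\nabla(q_j^\circ,g_j^\circ)$. Lemma 3(a), (8) and (9) give

$$
N_j(s)\le C_\sharp\frac{A_j}A\int_0^sH .\tag{17}
$$

For large $k$, all $O(r^\infty)$ errors are absorbed by the term $r^{98}$ in $H$. So $C_\sharp$ depends only on $\mu,\chi,\Omega$, as required in (6).

*The next smaller vortex.* Suppose $k<n$. In complex notation,
$$\overline{u_{k+1}(x)}=\int\phi_x\,\omega_{k+1},\qquad\phi_x(y)=\frac1{2\pi i(x-y)} .$$
Let $|x-x_{k+1}|\ge d/8$. Let $\psi$ be a standard cutoff, equal to $1$ on $D_{k+1}$ and supported in $2D_{k+1}$. Let $\pi_x$ be the quadratic Taylor polynomial of $\phi_x$ at $x_{k+1}$. Put
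$$\varphi_x=\pi_x+\psi(\phi_x-\pi_x),\qquad\Phi(x,t)=\int_0^t\mathcal B_{\varphi_x}(\omega_{k+1})\,dt' .$$

Adding the two equations in (3) gives
$$\frac d{dt}\int\psi\phi_x\,\omega_{k+1}=\nu\int g_{k+1}\Delta(\psi\phi_x)+\mathcal B_{\psi\phi_x}(\omega_{k+1})+\int\omega_{k+1}(u-u_{k+1})\cdot\nabla(\psi\phi_x).$$
On $D_{k+1}$, the functions $\phi_x$, $\psi\phi_x$ and $\varphi_x$ coincide and are harmonic. The Hessians of the last two are bounded by powers of $1/d$. By (9), up to errors $O(r^\infty)$:

- the integral on the left is $\overline{u_{k+1}(x)}$;
- the viscous term vanishes;
- the middle term is $\mathcal B_{\varphi_x}(\omega_{k+1})$;
- the last term is at most $CAr^{20}d^{-2}H$ in modulus.

Finally, $\|\omega_{k+1}(0)\|_1\le r^{100}$. We conclude that

$$
|\overline{u_{k+1}}-\Phi|\le r^{98}+r^{19}\int_0^sH\quad\text{on }\mathcal D .\tag{18}
$$

Next we compute $\Phi$. We have
$$\mathcal B_{\pi_x}=\frac{\mathcal B}{2\pi i(x-x_{k+1})^3},\qquad \|\nabla^2(\varphi_x-\pi_x)\|_\infty\le Cd^{-4}4^{-k}=Cd^{-2}.$$
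By scaling,
$$\int_0^t\mathcal B(\omega_{k+1})\,dt'=\rho Ar^{40}\int_{-\infty}^{\rho\tau}\mathcal B(\Theta_{k+1})=-\frac\pi{12}Ad^4c(s).$$
With (5) and (10), this gives
$$\Phi=-\frac{Ad^4c(s)}{24i\,(x-x_{k+1})^3}+O(Ad^2W).$$
The remainder is holomorphic in $x$. On $2D_k$ we have $x-x_{k+1}=\frac d2(1+O(d))$. Cauchy's estimate therefore yields

$$
|\Phi|\le CAdW\ \text{ on }\mathcal D,\qquad\partial_x\Phi=-2iAc+O(AdW)\ \text{ on }2D_k .\tag{19}
$$

For $k=n$, both (18) and (19) hold with $\Phi=0$.

*Closing the feedback.* Put $P=A(dW+rE)$. Then $P\ge r^{43}$. Since $e^{-\sigma s/2}P$ is nondecreasing, $\int_0^sP\le2P/\sigma$. Let $\Gamma=\sup_{[0,\hat s]}H/P$, which is finite. Using (15), (17)–(19) and $\sum_{j<k}A_j\le2A/\rho$, we get
$$\Gamma\le\Big(\frac{4C_\sharp}{\rho\sigma}+\frac{2r^{19}}\sigma\Big)\Gamma+C .$$
By (6), $H\le CP$.

We can now list the contributions to $v$. Note that $X+ry\in2D_k$ when $|y|\le4^{-k}/r$.

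- The vortices $j\ge k+2$ and the error in (18) contribute $O(P/A)$.
- By (9), on $2D_k$ the field $\sum_{j<k}u_j$ differs by $O(r^\infty)$ from the velocity generated by the perturbations $1_{D_j}\delta_j$. That velocity has Lipschitz constant at most $Cd^{-2}\sum r_jN_j\le Cd^{-2}P/A$ there. Since $A\ge d^{-2}$, the contribution is $O((1+|y|)P/A)$.
- By (19), $\overline\Phi$ contributes $\overline{-2icy}+O(|y|dW)$, and $\overline{-2icy}=\nabla^\perp\operatorname{Re}(cy^2)$.

This proves (16).

### Step 4. Vortex $k$ follows the unstable orbit

For $|y|\le4^{-k}/r$ we have $|\tilde v|\le C(1+|y|)E$. Elsewhere $|\tilde v|\le CE+2/r$, and (9) applies. With (13), this gives
$$\|\tilde v\cdot\nabla G^\circ\|+\|\tilde v\cdot\nabla(Q^\circ-\Omega)\|\le C\kappa E .$$
Transport–diffusion is contractive in $L^1$ and $L^4$. So the second equation in (14) gives
$$\|\tilde f(s)\|\le C\int_0^s\kappa E\le C10^{-4k}E(s).$$

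Since $-\nabla^\perp\operatorname{Re}(cy^2)\cdot\nabla\Omega=\operatorname{Re}(cZ)$, the first equation in (14) becomes

$$
\partial_sf+(U+w)\cdot\nabla f+Kf\cdot\nabla\Omega=\operatorname{Re}(cZ)+R,\tag{20}
$$

where
$$R=(a\tilde f-bf)/A-\tilde v\cdot\nabla(Q^\circ-\Omega)-(K\tilde f+v_1)\cdot\nabla\Omega .$$
We have $\|R\|\le C(\kappa+10^{-4k})E+CdW$. On any fixed ball $B$ we also have $|w-Kf|\le C_B(\kappa+10^{-4k}E+W)$. Since $\hat s=O(10^k)$, (11) and (13) imply

$$
\begin{gathered}
\int_0^{\hat s}\frac{\|R\|}E=o(1),\qquad\int_0^{\hat s}\|w-Kf\|_{L^\infty(B)}=o(1),\\
\int_0^s\|w\|_{L^\infty(B_3)}\le C\big(10^{-4k}+E(s)\big).
\end{gathered}\tag{21}
$$

By the last bound, there is a constant $N_0$ such that Lemma 5 applies on all subintervals of $[0,\min(\hat s,s_k-N_0)]$.

*Early times.* The function $f-f_1$ solves the equation of Lemma 5 with zero data and source $R-w\cdot\nabla f_1$. As $f_1$ is supported in $B_2$, (12) and (21) give

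$$
\|f-f_1\|\le\big(o(1)+CE\big)E\qquad\text{for }s\le\min(\hat s,s_k-N_0).\tag{22}
$$

*Later times.* Fix $N\ge N_0$ and suppose $\hat s\ge s_k-N$. Here $o(1)$ may depend on $M$ and $N$. Put $f_2(s)=f_*^{\zeta_k}(s-s_k)$ and $D=f-f_2$. By (12), (22) and Lemma 6,
$$\|D\|/E\le Ce^{-\sigma N}+o(1)\quad\text{at }s=s_k-N .$$
The function $D$ solves the equation of Lemma 5 with source
$$\big[\operatorname{Re}(cZ)+R-(w-Kf)\cdot\nabla f_2\big]-KD\cdot\nabla f_2 .$$
By (11) and (21), the integral over $[s_k-N,\hat s]$ of the norm of the bracket is $o(1)$. The last term has norm at most $C_ME\|D\|$.

Up to time $s_k-N_0$, apply Lemma 5 and Gronwall's inequality to $\|D\|/E$. The resulting constant is independent of $N$, because $\int_{-\infty}^{s_k}E=1/\sigma$. The remaining interval has length at most $N_0+M$. On it we use the transport estimate, which bounds $\frac d{ds}\|D\|$ by $C_M\|D\|$ plus the norm of the bracket. We obtain

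$$
\|f-f_2\|\le\big(C_Me^{-\sigma N}+o(1)\big)E\quad\text{on }[s_k-N,\hat s].\tag{23}
$$

Take $N$ large and then $k$ large. Use (22) for $s\le s_k-N$ and (23) afterwards. This gives $m\le(\Lambda-\frac12)E$ on $[0,\hat s]$, so $\hat s=s_k+M$.

On $[0,s_k-N]$ we have $\|f-f_2\|\le CE\le Ce^{-\sigma N/2}E^{1/2}$. Since $N$ is arbitrary, it follows that for every fixed $M$,

$$
\sup_{[0,s_k+M]}E^{-1/2}\big(\|f-f_2\|+\|\tilde f\|\big)=o(1).\tag{24}
$$

### Step 5. End of the induction

Up to a spatial translation, $\Theta_k(s-s_k)=Q^\circ+G^\circ+f+\tilde f$, and $Q^\circ+G^\circ$ is radial. For $s\le s_k$, (24) gives
$$\operatorname{dist}\Theta_k(s-s_k)\le(C_*+1)E^{1/2}.$$
For later times, use $\operatorname{dist}\Theta_k\le\|\Theta_k\|_1\le C_0$. This proves (i) with the same constant $C_0$.

By (13) and (24), $\mathcal B(\Theta_k(s))-\bar\zeta_k\beta(s)=o(1)$ uniformly for $s$ in bounded sets. Both terms are bounded by $C\min(1,e^{\sigma s/2})$, which is integrable against $e^{-\sigma s/\rho}$. Hence $I_k-\bar\zeta_kI_*=o(1)$, which proves (ii). ∎

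## 6. Proof of Theorem 1

Given $T>0$, fix $k\ge k_0$ large with $T_k\le T$. Write $A=A_k$ and $r=r_k$. Define a functional of the total vorticity by
$$J[\omega]=A^{-1}r^{-4}\int_0^{T_k}e^{-\lambda At/\rho}\,\mathcal B\big(1_{D_k}\omega(t)\big)\,dt .$$

Consider the approximate solutions $\omega=\omega^{n,\zeta}$ with $n>k$. By (8) and (9), $\|1_{D_k}\omega-\omega_k\|_1\le r^{100}$ on $[0,T_k]$. The part of the integral $I_k$ that comes from $t>T_k$ is at most $Ce^{-\sigma A(T_k-t_k)/\rho}\le Cr^{5/\rho}$. Also $e^{\sigma At_k/\rho}\le1/r$. So for $k$ large, independently of $n$ and $\zeta$, Proposition 7 gives
$$\big|e^{\lambda At_k/\rho}J[\omega^{n,\zeta}]-\bar\zeta_kI_*\big|\le|I_*|/2 .$$

In particular, $|J[\omega^{n,\zeta}]|\ge r|I_*|/2$. The continuous map $\zeta\mapsto J/|J|$ has degree $\pm1$, so it is onto $\mathbb S^1$.

Fix any $z\in\mathbb S^1$. For each $n$, choose $\zeta$ so that $J/|J|=z$, and call the corresponding solution $(u^n,h^n)$. Its data converge to $(0,h_0)$ in $L^2$.

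The energy equality bounds $(u^n,h^n)$ in $L^\infty L^2$ and $\nabla u^n$ in $L^2L^2$. The equations bound the time derivatives in $L^\infty H^{-3}$. By Arzelà–Ascoli and Aubin–Lions, along a subsequence $(u^n,h^n)(t)\rightharpoonup(u,h)(t)$ in $L^2$ for every $t$, and $u^n\to u$ in $L^2_{\rm loc}([0,\infty)\times\mathbb R^2)$. We can thus pass to the limit in $u^n\otimes u^n$ and $u^nh^n$.

The limit is a finite energy solution with data $(0,h_0)$. It inherits the $L^p$ bounds obtained by summing (8).

The vorticities converge weakly in $L^2$ at every time. The form $\mathcal B(1_{D_k}\cdot)$ has a Hilbert–Schmidt kernel, so it is weakly sequentially continuous on $L^2$. By dominated convergence, $J[\omega^n]\to J[\omega]$. Hence $J[\omega]\ne0$ and $J[\omega]/|J[\omega]|=z$.

Different values of $z$ therefore give solutions whose velocities differ on $[0,T_k]\subset[0,T]$. ∎

## 7. Proof of Theorem 2

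Fix $T>0$; constants may depend on $T$ and on the solutions. Let $(u,h)$ be any finite energy solution with the given data. Then $q\in L^\infty L^2$ and $g\in L^2L^2$ solve (3) in distributions on $(0,T)$, with $q(0)\in L^2\cap L^\infty$ and $g(0)\in L^2$.

**Regularity.** Let $\nu'\ge0$, and let $z\in L^2L^2$ solve $\partial_tz+\operatorname{div}(uz)=\nu'\Delta z$ with zero data. We claim that $z=0$, by the renormalization argument of [2].

Since $u\in L^2H^1$, the DiPerna–Lions commutator lemma ([6]; [2, Lemma 2.4]) shows that the mollification $z_\delta$ solves the same equation with a source tending to $0$ in $L^1L^1$. Test with $z_\delta/\sqrt{1+z_\delta^2}$ and discard the diffusion term, which has a favourable sign. This gives $\int\big(\sqrt{1+z_\delta^2}-1\big)\to0$, so $z=0$.

Consequently $q$ and $g$ coincide with the solutions of their scalar equations obtained by smoothing the drift and passing to the limit. They inherit the estimates that are uniform in divergence-free drifts. We apply three of these in turn.

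1. The energy estimate gives $g\in L^\infty L^2\cap L^2H^1$.
2. The source $bq-ag$ is then in $L^\infty L^2$. Nash's $L^2\to L^\infty$ bound $C(t-t')^{-1/2}$ for the advection–diffusion propagator gives $\|g(t)\|_\infty\le Ct^{-1/2}$.
3. The maximum principle for $e^{bt}q$ gives $q\in L^\infty L^\infty$.

By the Calderón–Zygmund inequality, $\|\nabla u(t)\|_p\le Cp\,t^{-1/2}$ for $2\le p<\infty$.

**Comparison.** We follow Yudovich [15], in the $\dot H^{-1}$ form familiar from [12]. Let $\delta q,\delta g,\delta u$ be the differences of two solutions, labelled 1 and 2. Then
$$
\begin{aligned}
\partial_t\delta q+\operatorname{div}(u_1\delta q+q_2\delta u)&=a\,\delta g-b\,\delta q,\\
\partial_t\delta g+\operatorname{div}(u_1\delta g+g_2\delta u-\nu\nabla\delta g)&=b\,\delta q-a\,\delta g .
\end{aligned}
$$
All the fluxes lie in $L^1L^2$ and the data vanish. So $\delta q=\Delta\phi_1$ and $\delta g=\Delta\phi_2$, where $\nabla\phi_i\in W^{1,1}(0,T;L^2)\cap L^\infty H^1$ vanishes at $t=0$. Moreover $\delta u=\nabla^\perp(\phi_1+\phi_2)$.

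Put $Y=\sum_i\|\nabla\phi_i\|_2^2$. We use
$$\int\Delta\phi\;u_1\cdot\nabla\phi=-\int\nabla u_1:\nabla\phi\otimes\nabla\phi,\qquad \|\nabla\phi\|_{2p/(p-1)}^2\le C\|\nabla\phi\|_2^{2-2/p}\|\Delta\phi\|_2^{2/p},$$
where $C$ is independent of $p\ge2$. Since $Y$ is bounded,
$$Y'\le C\|\nabla u_1\|_pY^{1-1/p}+C\big(1+\|q_2\|_\infty+\|g_2\|_\infty\big)Y\le Cp\,t^{-1/2}Y^{1-1/p}.$$

If $Y(t_0)=0$, then $Y(t)\le\big(2C(\sqrt t-\sqrt{t_0})\big)^p$. Letting $p\to\infty$ shows that $Y=0$ as long as $2C(\sqrt t-\sqrt{t_0})<1$. Finitely many such steps cover $[0,T]$. ∎

## References

1. C. Bardos, Y. Guo, W. Strauss, *Stable and unstable ideal plane flows*, Chinese Ann. Math. Ser. B 23 (2002).
2. L. Brandolese, A. V. Busuioc, D. Iftimie, C. F. Perusato, *On the role of the viscosity parameters in the large time asymptotics of 2D micropolar flows*, arXiv preprint, May 2026.
3. Á. Castro, D. Faraco, F. Mengual, M. Solera, *A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation*, arXiv:2404.15995.
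4. H. Choi, *Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity*, arXiv:2610.37653.
5. M. P. Coiculescu, *Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$*, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.
6. R. J. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989), 511–547.
7. B.-Q. Dong, Z. Zhang, *Global regularity of the 2D micropolar fluid flows with zero angular viscosity*, J. Differential Equations 249 (2010), 200–213.
8. T. Y. Hou, X. Qin, P. Song, W. Zhang, *Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity*, arXiv:2610.40553.
9. T. Y. Hou, X. Qin, P. Song, W. Zhang, *A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations*, arXiv:2610.40552.
10. T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
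11. J. Liu, S. Wang, *Initial-boundary value problem for 2D micropolar equations without angular viscosity*, arXiv:1705.05151.
12. G. Loeper, *Uniqueness of the solution to the Vlasov–Poisson system with bounded density*, J. Math. Pures Appl. 86 (2006).
13. G. Łukaszewicz, *Micropolar Fluids: Theory and Applications*, Birkhäuser, 1999.
14. L. Xue, *Wellposedness and zero microrotation viscosity limit of the 2D micropolar fluid equations*, Math. Methods Appl. Sci. 34 (2011).
15. V. I. Yudovich, *Non-stationary flow of an ideal incompressible liquid*, USSR Comput. Math. Math. Phys. 3 (1963).
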